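\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\GL}{\on{GL}}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\mC}{\mathcal C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mG}{\mathcal G}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\Ga}{\Gamma}
\newcommand{\Kb}{{\overline K}}
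\newcommand{\fd}{\mathfrak d}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\spe}{\mathrm{sp}}

\begin{document}

\title{Specialization of covers with bounded Sylow $p$-subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H30, 14F35; Secondary 11G20, 14G20}

\begin{abstract}
Consider a Galois cover of a hyperbolic curve over a complete discretely valued field of residue characteristic $p$. We show that it has the same wild ramification as a cover whose degree is bounded in terms of the type of the curve and the order of a Sylow $p$-subgroup. We deduce that for a smooth projective family in characteristic $p$, one finite stratification of the base makes the number of $G$-covers constant for all $G$ with Sylow $p$-subgroups of bounded order. We also deduce that all such covers of a given curve are defined, and have semistable reduction, over tame extensions of one finite extension of the ground field.
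\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Since Grothendieck \cite{SGA1}, it has been known that Galois covers of degree prime to $p$ behave in residue characteristic $p$ as they do in topology. Their number is constant in a smooth proper family, and they have potentially good reduction when the base has good reduction. Both statements fail when $p$ divides the order of the Galois group $G$. For one fixed $G$, the number of $G$-covers is still a constructible function on the base of a family. But by the work of Pop-Sa\"idi \cite{PS}, Raynaud \cite{Ra3} and Tamagawa \cite{Ta}, in a non-isotrivial family of curves of genus $\geq 2$ over $\overline\bF_p$, every closed point is a jump point for some $G$ (see also \cite{ST}).

On the arithmetic side, the known results are organized by the order $|G|_p$ of a Sylow $p$-subgroup. The field of moduli of a $G$-cover of $\bP^1-\{0,1,\infty\}$ is unramified at $p$ if $|G|_p=1$ (Beckmann \cite{Be}), and tamely ramified if $|G|_p=p$ (Wewers \cite{We}, building on Raynaud \cite{Ra2}). For cyclic Sylow subgroups, and under further hypotheses on $G$, Obus bounds the exponent of the wild monodromy \cite{Ob1} and the conductor of the field of moduli \cite{Ob2}. Bouw-Wewers \cite{BW} describe the reduction of certain families of four-point covers with $|G|_p=p$. These works use differential forms attached to cyclic inertia groups. They lead one to ask whether $|G|_p$ alone controls both the jump loci and the wild monodromy, for arbitrary $G$. This is not formal. Already the condition $|G|_p=p$ allows infinitely many simple groups, for example the groups $\on{PSL}_2(\bF_q)$ with $p$ odd and exactly dividing $q^2-1$.

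We answer both parts of this question affirmatively. Fix $e\geq 0$, and consider all finite groups $G$ with $|G|_p\leq p^e$.
\begin{itemize}
\item For a smooth projective family in characteristic $p$, of any relative dimension, there is one finite stratification of the base along which the number of $G$-covers is constant for all these $G$ at once (Theorem \ref{T:strat}). Tame ramification along a normal crossings divisor is allowed. The case $e=0$ is Grothendieck's specialization theorem.
\item For a hyperbolic curve over a complete discretely valued field $K$ with algebraically closed residue field of characteristic $p$, there is one finite extension $K_e/K$ such that all these $G$-covers are defined, and have semistable reduction, over tame extensions of $K_e$. Its degree is bounded in terms of $p$, $e$ and the type of the curve (Theorem \ref{T:mon}). In particular, the $p$-part of the ramification index at $p$ of the field of moduli of a three-point $G$-cover is bounded in terms of $|G|_p$.
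\end{itemize}
We know of no earlier result of the first kind for any $e\geq 1$, nor of the second kind for arbitrary groups when $e\geq 2$. On the other hand, our bounds are not explicit, so they do not recover the precise results quoted above in the cases where those apply.

Both statements come from a wild form of Abhyankar's lemma (Theorem \ref{T:main}): a $G$-cover has the same wild ramification as some cover of bounded degree, with no new branch points. Section \ref{S:local} contains the input from characteristic $p$, which is a compactness statement for covers with prescribed completions. In Section \ref{S:wild} we extract from the stable reduction of a cover a datum of bounded size, and we build a small cover from this datum by patching. The applications are given in Section \ref{S:appl}.

\medskip
\noindent{\bf Conventions.} Throughout, $k$ is an algebraically closed field of characteristic $p$, and $R$ is a complete discrete valuation ring with residue field $k$, uniformizer $\varpi$ and fraction field $K$ (of characteristic $0$ or $p$). By a \emph{pair} over a scheme $S$ we mean a smooth projective $S$-scheme $X$ with geometrically connected fibers, together with a relative normal crossings divisor $D$, possibly empty. A pair of relative dimension one has \emph{type} $(g,r)$ if $X$ has genus $g$ and $D$ has degree $r$. It is \emph{hyperbolic} if $2g-2+r>0$.

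A \emph{tame cover} of a pair over a field is a finite \'etale cover of $X-D$ that is tamely ramified along $D$, or equivalently the normalization of $X$ in such a cover. Galois covers are connected. Over an algebraically closed field we write $\pi(X)$ for the tame fundamental group of the pair. It is topologically finitely generated (by $2g+r$ elements for a curve), and it is invariant under extension of the algebraically closed base field (\cite[XIII]{SGA1}, \cite{EK}). Homomorphisms of profinite groups are continuous.

\section{Covers with prescribed completions}\label{S:local}
Suppose that at finitely many points of a curve over $k$ we prescribe extensions of the completed local fields, up to tame extensions. There may be no cover that has these completions and is \'etale elsewhere, and we will not try to decide when there is one. What we need is that if such a cover exists, then one of bounded degree exists. We prove this in \S\ref{SS:real}, after recalling the patching theorem.

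\subsection{Patching}\label{SS:patch}
Let $\mX$ be a normal connected flat projective curve over $R$, with function field $F$ and reduced closed fiber $\mX_k$. Let $\mP$ be a finite set of closed points that contains the singular points of $\mX_k$ and meets every irreducible component. The connected components $U$ of $\mX_k-\mP$ are smooth affine curves, and we let $C_U$ be the smooth compactification of $U$.

Let $\widehat R_U$ be the ring of functions on the formal completion of $\mX$ along $U$. For a closed point $Q$, let $\widehat R_Q$ be the completed local ring of $\mX$ at $Q$. Their fraction fields are denoted by $F_U$ and $F_Q$. A \emph{branch} at $P\in\mP$ is a height one prime $\wp$ of $\widehat R_P$ containing $\varpi$. Branches correspond to the points of $\bigsqcup_U(C_U-U)$. If $\wp$ is a branch at $P$ lying on $C_U$, then the completion $F_\wp$ of $F_P$ at $\wp$ contains $F_U$. Its residue field $\kappa_\wp$ is the completion of $k(U)$ at $\wp$.

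\begin{theorem}[{\cite[Theorem 6.4, \S 7]{HH}, \cite[\S 3]{HHK}}]\label{T:patch}
Base change is an equivalence from the category of finite \'etale $F$-algebras to the category of the following data: finite \'etale algebras $E_U$ over $F_U$ for all $U$ and $E_P$ over $F_P$ for all $P\in\mP$, together with an isomorphism $E_U\otimes F_\wp\cong E_P\otimes F_\wp$ for every branch $\wp$ at $P$ lying on $C_U$.
\end{theorem}

As $\mX$ is excellent, normalization commutes with base change to $\widehat R_U$ and $\widehat R_Q$. So the ramification of a patched algebra can be read off from the $E_U$ and $E_P$.

A finite \'etale cover of $U$ lifts uniquely to $\widehat R_U$, and we call the resulting $F_U$-algebra its \emph{unramified lift}. The lifts of the connected covers form a Galois extension $F_U^\ur/F_U$ with group $\Pi_U:=\pi_1(U)$. In the same way we have $F_\wp^\ur/F_\wp$, whose group is the absolute Galois group $\Pi_\wp$ of $\kappa_\wp$. Unramified lifts are compatible with base change from $F_U$ to $F_\wp$.

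\subsection{Local data and their realizations}\label{SS:real}
Let $M$ be a finite separable extension of $k((t))$. We write $n(M)$ for its degree and $\delta(M)$ for the exponent of its different. For $m$ prime to $p$, let $M(m)$ be the unique extension of $M$ of degree $m$. It is Galois over $k((t))$ if $M$ is, and
\begin{equation}\label{E:diff}
\frac{\delta(M(m))+1}{n(M(m))}=\frac{\delta(M)+1}{n(M)}\geq 1.
\end{equation}
After choosing a uniformizer $y$ of $M$, we have $t=\varphi(y)$ for a power series $\varphi$ with $\on{ord}\varphi=n(M)$ and $\on{ord}\varphi'=\delta(M)$. We then write $M=M_\varphi$. The extension $M(m)$ is given by $\varphi(y^m)$.

\begin{lemma}\label{L:jet}
If $\psi\equiv\varphi \bmod y^{2\delta+2}$, where $\delta=\delta(M_\varphi)$, then $M_\psi\cong M_\varphi$ over $k((t))$.
\end{lemma}
\begin{proof}
Newton's method, started at $z=y$, gives a solution $z\in k[[y]]$ of $\varphi(z)=\psi(y)$ with $z\equiv y\bmod y^{\delta+2}$. This $z$ is a uniformizer of $M_\psi$.
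\end{proof}

\begin{definition}
A \emph{local datum} $\fd=(C,(x_b,M_b)_{b\in B})$ over $k$ consists of a smooth projective curve $C$, not necessarily connected, distinct closed points $x_b$ with at least one on each component, and finite separable extensions $M_b$ of the completed local fields at the $x_b$. Its \emph{size} is the maximum of $|B|$, the genera of the components, and the numbers $n(M_b)$ and $\delta(M_b)$.

Let $m=(m_b)$ be a tuple of positive integers prime to $p$. An \emph{$m$-realization} of $\fd$ is a finite morphism $C'\to C$ of constant positive degree, with $C'$ a smooth projective curve, that is \'etale away from the $x_b$ and whose completed local field at every point above $x_b$ is isomorphic to the extension $M_b(m_b)$.
\end{definition}

We do not require a realization to be connected or Galois. Note that each $m_b$ is at most its degree.

\begin{prop}\label{P:compact}
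For every $c$ there is $c'=c'(c,p)$ with the following property. If a local datum of size $\leq c$ has an $m$-realization, then it has an $m'$-realization of degree $\leq c'$, for some $m'$ such that $m'_b=m'_{b'}$ whenever $m_b=m_{b'}$.
\end{prop}
\begin{proof}
We may fix the genera, the set $B$ with its distribution among the components, the numbers $n_b=n(M_b)$ and $\delta_b=\delta(M_b)$, and a partition of $B$. From now on we only consider tuples $m$ that are constant on the parts of this partition.

By Lemma \ref{L:jet} and the existence of Hilbert schemes, there is an affine scheme $T$ of finite type over $\bF_p$ with the following structures.
\begin{itemize}
\item A smooth projective curve $\mC/T$, which is a disjoint union of curves with geometrically connected fibers, with disjoint sections $x_b$ and formal parameters $t_b$ along them.
\item Polynomials $\varphi_b\in\mO(T)[y]$ such that $\varphi_b/y^{n_b}$ and $\varphi_b'/y^{\delta_b}$ are units of $\mO(T)[[y]]$.
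\end{itemize}
They can be chosen so that every local datum with the fixed invariants, over any $k$, is isomorphic to the fiber $\fd_\tau$ at some $\tau\in T(k)$.

Let $T'\subset T$ be an integral closed subscheme, and suppose that $\fd_\tau$ has an $m$-realization $C'$ of degree $n$ for one geometric point $\tau$ of $T'$. We claim that the same is true, with the same $m$ and $n$, for all geometric points of a dense open subset of $T'$. The proposition follows from this by noetherian induction. Indeed, either no geometric point of $T'$ admits a realization, or the claim reduces us to a proper closed subset of $T'$.

To prove the claim, we first pass to the generic point. After enlarging $k$, there is a morphism from $\Spec R$ to $T'$, with $R=k[[\varpi]]$, that extends $\tau$ and maps the generic point to the generic point. We apply \S\ref{SS:patch} to each component of $\mC_R$, with $\mP$ the set of the points $x_b$ on its closed fiber. Let $E_U$ be the unramified lift of $C'|_U$. For $P=x_b$ we have $\widehat R_P=R[[t_b]]$. Consider the homomorphism
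\[
R[[t_b]]\to R[[y]],\qquad t_b\mapsto\varphi_b(y^{m_b}).
\]
It is finite free. It is \'etale away from $y=0$, since the derivative of $\varphi_b(y^{m_b})$ is a unit times a power of $y$. Let $E_P$ be the product of copies of $\on{Frac}R[[y]]$, one for each point of $C'$ above $x_b$. The algebras $E_U\otimes F_\wp$ and $E_P\otimes F_\wp$ are unramified and have isomorphic residue algebras, so they are isomorphic. Theorem \ref{T:patch} gives a cover of $\mC_K$ of degree $n$ that is \'etale away from the $x_b$. Its completions above $x_b$ are $K((y))$, with $t_b=\varphi_b(y^{m_b})$. Its base change to $\Kb$ is an $m$-realization.

Next we spread out this realization. At each point $z$ above $x_b$, choose a rational function $y_z$ that is a local parameter and satisfies $t_b\equiv\varphi_b(y_z^{m_b})\bmod y_z^{\nu}$, where $\nu=2m_b(\delta_b+1)$. The cover, the points $z$, the functions $y_z$ and these congruences are defined over a finitely generated $\mO(T')$-subalgebra $A\subset\Kb$. After enlarging $A$, the cover is smooth over $A$, finite of degree $n$ over $\mC_A$ and \'etale away from the $x_b$, the sections $z$ exhaust the preimage of $x_b$, and $y_z$ is a parameter along $z$. By Lemma \ref{L:jet}, every geometric fiber over $\Spec A$ is an $m$-realization. The image of $\Spec A\to T'$ contains a dense open subset, which proves the claim.
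\end{proof}

\begin{remark}
The passage to the generic point is an instance of the principle that deformations of a cover of curves can be prescribed locally at the branch points. See \cite{HS,BM}. The noetherian induction is the reason why our bounds are not explicit.
\end{remark}

\subsection{The $p$-cohomology of a curve}
We record two well-known facts. Let $C$ be a smooth projective connected curve over $k$, let $U\subset C$ be a non-empty open subset, and let $\Pi=\pi_1(U)$. For $x\in C-U$, let $\Pi_x$ be the absolute Galois group of the completed local field at $x$.

\begin{lemma}\label{L:coh}
\begin{enumerate}
\item Let $Z$ be a finite abelian $p$-group with trivial action. Then $H^2(\Pi,Z)=0$, and $\Hom(\Pi,Z)\to\prod_{x\in C-U}\Hom(\Pi_x,Z)$ is surjective.
\item The tame quotient $\Pi^t$ of $\Pi$ has $p$-cohomological dimension $\leq 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
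By the Artin-Schreier sequence and d\'evissage, the \'etale cohomology groups $H^2(U,Z)$ and $H^2(C,Z)$ vanish. The former contains $H^2(\Pi,Z)$. The surjectivity follows from the exact sequence
\[
H^1(U,Z)\to\bigoplus_xH^2_x(C,Z)\to H^2(C,Z),
\]
as $H^2_x(C,Z)=\Hom(\Pi_x,Z)$.

Every open subgroup of $\Pi^t$ is again the tame fundamental group of a curve. So for (2) it suffices to split a central extension $\widetilde\Pi$ of $\Pi^t$ by $\bZ/p$. By (1), the map $\Pi\to\Pi^t$ lifts to $f:\Pi\to\widetilde\Pi$. Each $\Pi_x\to\Pi^t$ has a lift $f_x$ that is trivial on the wild inertia, because the tame quotient of $\Pi_x$ has order prime to $p$. By (1) again, we can multiply $f$ by a character so that it restricts to every $f_x$. Then $f$ factors through $\Pi^t$.
\end{proof}

\section{The wild part of a cover}\label{S:wild}
In this section $(X,D)$ is a hyperbolic pair of type $(g,r)$ over $K$, with no assumption on its reduction. We let $Y\to X_\Kb$ be a Galois tame cover with group $G$, and assume that $|G|_p\leq p^e$. In the stable reduction of $Y$, neither the stabilizers of components nor those of nodes have bounded order. We will forget the former, and divide the latter by a central subgroup of order prime to $p$. What is left is a local datum of bounded size.

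\subsection{The stable model}\label{SS:stable}
After a finite extension of $K$, the cover, the action of $G$ and the points above $D$ are defined over $K$. We may also assume that $Y$, marked by these points, has a stable model $\mY$ over $R$ (\cite{DM,Kn}). The action of $G$ extends to $\mY$. Put
\[
\mX=\mY/G,\qquad F=K(X),\qquad L=K(Y).
\]
A point of $\mY_k$ is \emph{special} if it is a node or a marked point. For an irreducible component $V$ of $\mY_k$, let $G_V$ be its stabilizer, and let $I_V\subset G_V$ be the subgroup acting trivially on $V$.

The following lemma is essentially \cite[2.4.11]{Ra2}. We include the proof because our hypotheses on $K$ and $X$ are weaker.

\begin{lemma}\label{L:stab}
\begin{enumerate}
\item The group $I_V$ is a $p$-group, and $\mX_k$ is reduced. The residue field of $L^{I_V}$ at $V$ consists of the $|I_V|$th powers in $k(V)$. It is Galois with group $G_V/I_V$ over the function field of the image of $V$.
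\item If $y\in V$ is not special, its stabilizer is $I_V$, and its image is a smooth point of $\mX_k$.
\item If $y$ is special, its stabilizer $J$ preserves each branch of $\mY_k$ at $y$. Moreover $J=J_p\rtimes J'$, with $J_p$ a $p$-group and $J'$ cyclic of order prime to $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $\varpi$ is a $G$-invariant uniformizer at the generic point of $V$. So the ramification index is one, and the inertia group is a $p$-group. It follows that $\mX_k$ is generically reduced, hence reduced as $\mX$ is normal. The residue extension of $L/L^{I_V}$ is purely inseparable of degree $|I_V|$, and $k(V)$ has only one subfield containing $k$ over which it is purely inseparable of this degree.

(2) Write $\widehat\mO_{\mY,y}=R[[u]]$, and let $\sigma\neq 1$ fix $y$. If $\sigma(u)-u$ were non-zero modulo $\varpi$, it would have a zero in the open unit disc, by Weierstrass preparation. This would be an unmarked fixed point of $\sigma$ on $Y$, which is impossible. So $\sigma\in I_V$. The ring of invariants $R[[u]]^{I_V}$ is the power series ring in the norm of $u$.

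(3) Suppose that $\widehat\mO_{\mY,y}=R[[u,v]]/(uv-a)$ and that $\sigma$ exchanges the two branches. Then $\sigma(u)-u$ restricts to a uniformizer on each branch, so the quotient of $\widehat\mO_{\mY,y}$ by it is non-zero and finite flat over $R$. This again gives an unmarked fixed point on $Y$. Hence $J$ preserves the branches.

Now $J$ acts on the cotangent line of a branch through a character. An element of order prime to $p$ in its kernel acts trivially on the branch, so it lies in some $I_V$ and is trivial. Thus the kernel is a $p$-group, and the quotient is cyclic of order prime to $p$.
\end{proof}

Until the end of \S\ref{SS:datum} we assume that $\mY_k$ has a special point, so that every component contains one. Let $\mP\subset\mX_k$ be the image of the set of special points. By Lemma \ref{L:stab} we are in the situation of \S\ref{SS:patch}.

For $P\in\mP$, choose $y$ above $P$, with stabilizer $J=J_p\rtimes J'$. Let $A=\widehat\mO_{\mY,y}$ and $L_P=\on{Frac}A$, so that $\Gal(L_P/F_P)=J$. Let $\Theta_P$ be the centralizer of $J_p$ in $J'$. It is the prime-to-$p$ part of the center of $J$. Put $\theta_P=|\Theta_P|$ and $L_P^\flat=L_P^{\Theta_P}$. Since $J'/\Theta_P$ embeds into $\Aut(J_p)$, we have
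\begin{equation}\label{E:h}
[L_P^\flat:F_P]\leq h:=p^e\cdot(p^e)!.
\end{equation}

If $y$ is a node, write $A=R[[u,v]]/(uv-a)$ with $a\in R$. If $y$ is marked, write $A=R[[u]]$ with $u=0$ the marked section. In both cases $J$ preserves the divisor of $u$, so $\sigma(u)/u\in A^\times$ for all $\sigma\in J$. Averaging over $\Theta_P$ changes $u$ by a unit, and lets us assume that $\Theta_P$ acts on $u$ through a character. This character is faithful, by the proof of Lemma \ref{L:stab}(3).

Put $w=u^{\theta_P}\in L_P^\flat$. For $m$ prime to $p$, we define
\[
L_P^\flat(m)=L_P^\flat(w^{1/m}).
\]
Then $L_P=L_P^\flat(\theta_P)$. The field $L_P^\flat(m)$ is Galois over $F_P$, because each $\sigma(w)/w$ is a unit of the strictly henselian ring $A^{\Theta_P}$, and therefore an $m$th power.

\subsection{The local datum of a cover}\label{SS:datum}
Let $\wp$ be a branch at $P$. By Lemma \ref{L:stab}(3), $L_\wp=L_P\otimes F_\wp$ is a field. It is Galois over $F_\wp$ with group $J$. Its inertia group is $I=I_V$, where $V$ is the component containing the corresponding branch at $y$. We let
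\[
M_\wp=\text{the residue field of }L_\wp^{I\times\Theta_P}.
\]
This is a Galois extension of $\kappa_\wp$ of degree $\leq h$, and the residue field of $L_\wp^I$ is $M_\wp(\theta_P)$. We attach to $Y$ the local datum
\[
\fd(Y)=\Bigl(\bigsqcup_UC_U,\ (\wp,M_\wp)_\wp\Bigr).
\]

\begin{prop}\label{P:bounded}
The size of $\fd(Y)$ is bounded in terms of $g,r,p,e$. It has a $\theta$-realization, where $\theta_\wp=\theta_P$ for every branch $\wp$ at $P$.
\end{prop}
\begin{proof}
Let $V$ be a component of $\mY_k$ above $U$, and $\widetilde V$ its normalization. By Lemma \ref{L:stab}, a Frobenius twist of $\widetilde V$ is a Galois cover of $C_U$ with group $G_V/I_V$. It is \'etale over $U$, and its completions above $\wp$ are $M_\wp(\theta_P)$. Taking suitable numbers of copies of these covers gives a $\theta$-realization.

For the size, put
\[
\lambda_U=2g(C_U)-2+\sum_{\wp\in C_U-U}\frac{\delta(M_\wp)+1}{n(M_\wp)}.
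\]
Let $\nu_V$ be the number of points of $\widetilde V$ above special points. The Riemann-Hurwitz formula and \eqref{E:diff} give
\[
2g(\widetilde V)-2+\nu_V=|G_V/I_V|\cdot\lambda_U.
\]
The left side is positive because $\mY$ is stable. As $n(M_\wp)\leq h$, we obtain $\lambda_U\geq 1/h!$.

On the other hand, the sum of the left sides over all $V$ is the degree of the log canonical divisor of $Y$. This degree is $|G|(2g-2+r)$, since the cover is tame. There are $|G|/|G_V|$ components above $U$. So, choosing one $V$ for each $U$, we get
\begin{equation}\label{E:vc}
\sum_U\frac{\lambda_U}{|I_V|}=2g-2+r.
\end{equation}
Thus $\sum_U\lambda_U\leq p^e(2g-2+r)$. This bounds the number of the $U$ and each $\lambda_U$. By the inequality in \eqref{E:diff}, it then bounds the genera, the number of branches and the $\delta(M_\wp)$.
\end{proof}

\begin{remark}
Formula \eqref{E:vc} is a coarse relative of the vanishing cycles formulas of Raynaud \cite[3.4.2]{Ra2} and Obus \cite{Ob1}. It says nothing about the shape of the reduction, but it holds for every group.
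\end{remark}

We also need to know the fields $L_P^\flat(m)$ along the branches. Put $\Ga_\wp=\Gal(L_\wp F_\wp^\ur/F_\wp)$. This is an extension of $\Pi_\wp$ by $I$.

\begin{lemma}\label{L:branch}
Let $m$ be prime to $p$. If $y$ is a node, assume that $a$ is an $m$th power in $R$. Then $L_P^\flat(m)\otimes F_\wp$ is a subfield of $L_\wp F_\wp^\ur$. The corresponding subgroup $H_\wp\subset\Ga_\wp$ is normal, commutes with $I$, and maps isomorphically onto the absolute Galois group of $M_\wp(m)$.
\end{lemma}
\begin{proof}
At a node, the assumption on $a$ shows that $u^{\theta_P}$ and $v^{\theta_P}$ define the same field $L_P^\flat(m)$. So we may assume that $u$ is a unit at $\wp$. Then $w$ reduces to a uniformizer of the residue field of $L_\wp^\flat:=L_\wp^{\Theta_P}$. Therefore $L_P^\flat(m)\otimes F_\wp$ is the unique unramified extension of $L_\wp^\flat$ of degree $m$.

The residue field of $L_\wp^\flat$ is purely inseparable over $M_\wp$, of degree $|I|$. So this extension is the compositum of $L_\wp^\flat$ with the unramified lift of $M_\wp(m)$, and that lift is its maximal unramified subextension. This determines the image of $H_\wp$ in $\Pi_\wp$. The subgroup $H_\wp$ is normal because $L_P^\flat(m)/F_P$ is Galois. Finally $H_\wp\cap I=1$, since $I$ acts faithfully on $L_\wp^\flat$. So the two normal subgroups $H_\wp$ and $I$ commute.
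\end{proof}

\subsection{A wild Abhyankar lemma}
Recall that a valuation of $\Kb(X)$ is of \emph{type $2$} if it extends the valuation of $\Kb$ and its residue field is transcendental over $k$. The valuations given by components of closed fibers of models of $X$ are of this type. The value group of such a valuation is divisible, so its inertia groups in Galois extensions are $p$-groups.

\begin{definition}
Two Galois covers $Y$ and $Y'$ of $X_\Kb$ have the \emph{same wild ramification} if their compositum is unramified over both $Y$ and $Y'$ at all valuations of type $2$. In other words, the inertia groups of the compositum inject into both Galois groups.
\end{definition}

\begin{theorem}\label{T:main}
There is an integer $N=N(g,r,p,e)$ with the following property. Let $(X,D)$ be a hyperbolic pair of type $(g,r)$ over $K$, and let $Y\to X_\Kb$ be a Galois tame cover with group $G$, where $|G|_p\leq p^e$. Then there is a Galois tame cover $Y'$ of the same pair, of degree $\leq N$, that has the same wild ramification as $Y$.
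\end{theorem}
\begin{proof}
We keep the notation of \S\ref{SS:stable}. In this proof, ``bounded'' means bounded in terms of $g,r,p,e$.

Suppose first that $\mY_k$ has no special point. Then it is smooth of genus $\geq 2$, and $G$ acts faithfully on it by \cite[1.11]{DM}. By Lemma \ref{L:stab}(2), the action on $\mY$ is free, and we take $Y'=X_\Kb$.

Otherwise we apply Propositions \ref{P:bounded} and \ref{P:compact}. They give an $m$-realization of $\fd(Y)$ of degree at most a bounded number $c'$, where $m_\wp=m_P$ only depends on the point $P$ under $\wp$. Since $c'$ is known in advance, we may have chosen $K$ so large that at every node, $a$ is a $j$th power for all $j\leq c'$ prime to $p$. Put
\[
E_P=L_P^\flat(m_P).
\]
This field has bounded degree over $F_P$ by \eqref{E:h}, and Lemma \ref{L:branch} applies to it.

\smallskip
\emph{Step 1: a cover of $U$.} Fix $U$ and a component $V$ above it, and write $I=I_V$. Let $L_U$ be the corresponding factor of $L\otimes F_U$. It is Galois over $F_U$ with group $G_V$, and $L_U\cap F_U^\ur=L_U^I$ by Lemma \ref{L:stab}. So $\Ga=\Gal(L_UF_U^\ur/F_U)$ fits into an exact sequence
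\[
1\to I\to\Ga\to\Pi_U\to 1.
\]
For each $\wp\in C_U-U$ there is a homomorphism $\Ga_\wp\to\Ga$, well defined up to conjugation. It lies over $\Pi_\wp\to\Pi_U$ and identifies the two inertia groups.

Let $U'\to U$ be the compositum of the following two connected Galois \'etale covers. The first is the Galois closure of the restriction to $U$ of our realization. Its completions above $\wp$ are $M_\wp(m_P)$, because this field is Galois over $\kappa_\wp$. The second is defined by the kernel of the outer action $\Pi_U\to\on{Out}(I)$. This action factors through $G_V/I$, and $\Theta_P$ centralizes $I$, so the completions of the second cover are contained in $M_\wp$. Thus $U'\to U$ has bounded degree, and its completions above $\wp$ are $M_\wp(m_P)$.

\smallskip
\emph{Step 2: an extension of $F_U$.} Let $\Ga'\subset\Ga$ be the preimage of $\pi_1(U')$, and let $Z$ be the center of $I$. The group $\Ga'$ acts on $I$ by inner automorphisms. So the centralizer of $I$ in $\Ga'$ is a central extension of $\pi_1(U')$ by $Z$. It splits by Lemma \ref{L:coh}(1). Hence $\Ga'\cong I\times\pi_1(U')$, and we obtain a homomorphism $\rho_0:\Ga'\to I$ that is the identity on $I$.

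The points at infinity of $U'$ above $\wp$ correspond to the double cosets $\Ga'\backslash\Ga/\Ga_\wp$. For each such point $x$, choose a corresponding conjugate $\iota_x:\Ga_\wp\to\Ga$. By Step 1 and Lemma \ref{L:branch}, we have
\[
\iota_x^{-1}(\Ga')=I\times H_\wp,
\]
and $H_\wp$ is identified with the local Galois group of $U'$ at $x$. Since $H_\wp$ commutes with $I$, the homomorphism $\rho_0\iota_x$ maps $H_\wp$ into $Z$. By Lemma \ref{L:coh}(1), there is a homomorphism $\psi:\pi_1(U')\to Z$ that agrees with $\rho_0\iota_x$ on $H_\wp$ for every $x$. Then $\rho=\rho_0\psi^{-1}:\Ga'\to I$ is a homomorphism that is the identity on $I$ and kills every $\iota_x(H_\wp)$.

Let $H=\ker\rho$, and let $E_U$ be its fixed field. It has bounded degree $|I|\cdot\deg(U'/U)$ over $F_U$. We have $H\cap I=1$ and $\iota_x^{-1}(H)=H_\wp$. As $H$ is normal in $\Ga'$ and $H_\wp$ is normal in $\Ga_\wp$, the stabilizer in $\Ga_\wp$ of every point of $\Ga/H$ equals $H_\wp$. This means that $E_U\otimes F_\wp$ is a product of copies of the field $E_P\otimes F_\wp$.

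\smallskip
\emph{Step 3: patching.} Let $n$ be the least common multiple of the degrees of all the $E_U$ and $E_P$. It is bounded. Replace each of these fields by the product of copies of it that has total degree $n$. Over each $F_\wp$, the two resulting algebras are isomorphic by Step 2. So Theorem \ref{T:patch} gives a finite \'etale $F$-algebra of degree $n$ that induces them. Let $L'$ be its splitting field. It is Galois over $F$ of degree $\leq n!$. Let $Y'\to X_\Kb$ be the cover with function field $L'\Kb$.

\smallskip
\emph{Step 4: ramification.} Let $Q$ be a closed point of $\mX$. If $Q=P\in\mP$, then
\begin{equation}\label{E:atP}
LF_P=L_P^\flat(w^{1/\theta_P}),\qquad L'F_P=L_P^\flat(w^{1/m_P}).
\end{equation}
If $Q\in U$, then the absolute Galois group of $F_Q$ maps to $\Ga$ with image in $I$, because $\widehat R_Q$ is strictly henselian. The group $I$ acts faithfully on $L_U$ and on $\Ga/H$. Hence
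\begin{equation}\label{E:atQ}
LF_Q=L'F_Q.
\end{equation}
Every closed point of $X$ specializes to some $Q$, and on the generic fiber $w$ vanishes only above $D$. So \eqref{E:atP} and \eqref{E:atQ} show that $Y'$ is \'etale over $X-D$ and tame along $D$.

They also show that for every $Q$, the field $LL'F_Q$ has degree prime to $p$ over both $LF_Q$ and $L'F_Q$. Now let $\xi$ be a valuation of type $2$ of $LL'\Kb$. Its inertia group over $\Kb(X)$ is a $p$-subgroup of $\Gal(LL'/F)$. The valuation has a center on the normalization of $\mX$ in $LL'$, and the inertia group fixes every closed point in the closure of this center. So it is contained in $\Gal(LL'F_Q/F_Q)$ for some $Q$. Being a $p$-group, it acts faithfully on $L$ and on $L'$.
\end{proof}

\begin{remark}
The idea of replacing a cover by a smaller one with the same behaviour along the inseparable components goes back to the auxiliary cover of Raynaud \cite{Ra2}, which is also central to \cite{We}. The auxiliary cover is explicit, but it has additional branch points, and these vary with $Y$. For our applications it is essential that $Y'$ has none, so that it belongs to a finite set depending only on $(X,D)$ and $e$.
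\end{remark}

Let $X_e\to X_\Kb$ be the compositum of all Galois tame covers of degree $\leq N$. Its degree is bounded in terms of $g,r,p,e$. Let $\pi^{(e)}$ be the quotient of $\pi(X_\Kb)$ by the intersection of all open normal subgroups whose index is not divisible by $p^{e+1}$.

\begin{cor}\label{C:absorb}
Let $Y\to X_\Kb$ be the Galois cover given by a finite quotient of $\pi^{(e)}$. Then the compositum of $Y$ and $X_e$ is unramified over $X_e$ at all valuations of type $2$.
\end{cor}
\begin{proof}
By Theorem \ref{T:main}, an element of an inertia group that acts trivially on $X_e$ acts trivially on every Galois tame cover with $|G|_p\leq p^e$. So its image in $\pi^{(e)}$ is trivial.
\end{proof}

\section{Specialization and monodromy}\label{S:appl}
We now derive the two results announced in the introduction. The first one holds for a larger class of groups, which we define here.

\begin{definition}
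Let $\mG_e$ be the class of finite groups $G$ such that
\[
|A|_p\cdot|G/C_G(A)|_p\leq p^e
\]
for every chief factor $A$ of $G$ of order divisible by $p$. Here $C_G(A)$ is the kernel of the conjugation action on $A$.
\end{definition}

This class is closed under quotients. Every group with $|G|_p\leq p^e$ lies in $\mG_{2e}$, and every $p$-group lies in $\mG_1$.

\subsection{Curves with good reduction}
Let $(\mX,\mD)$ be a pair over $R$, and let $\xi$ be the valuation of $\Kb(\mX)$ defined by the closed fiber. There is a surjective specialization homomorphism
\[
\spe:\pi(\mX_\Kb)\to\pi(\mX_k),
\]
whose kernel is topologically generated by the inertia groups at $\xi$ (\cite[X, XIII]{SGA1}). Indeed, a tame cover with trivial inertia at $\xi$ is unramified along the closed fiber after a finite extension of $K$. By purity and Abhyankar's lemma it then extends to a tame cover of $(\mX,\mD)$, and these are equivalent to tame covers of the closed fiber. Note that the inertia groups at $\xi$ are pro-$p$ groups.

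\begin{theorem}\label{T:sp}
Let $(\mX,\mD)$ be a hyperbolic pair of type $(g,r)$ over $R$. Suppose that every homomorphism from $\pi(\mX_\Kb)$ to a group of order $\leq N(g,r,p,e)$ factors through $\spe$. Then so does every homomorphism $f:\pi(\mX_\Kb)\to G$ with $|G|_p\leq p^e$, or with $G\in\mG_e$.
\end{theorem}
\begin{proof}
First let $|G|_p\leq p^e$, and let $Y$ be the cover defined by $\ker f$. The cover $Y'$ of Theorem \ref{T:main} has trivial inertia at $\xi$ by assumption. Hence so does $Y$.

For $G\in\mG_e$ we use induction on $|G|$. Let $A$ be a minimal normal subgroup. By induction, $f(\ker\spe)\subset A$. If $|A|$ is prime to $p$, we are done, since $\ker\spe$ is generated by pro-$p$ groups. If $A$ is non-abelian of order divisible by $p$, the first case applies to $G/C_G(A)$, and $f(\ker\spe)\subset A\cap C_G(A)=1$.

It remains to treat an elementary abelian $p$-group $A$. By Lemma \ref{L:coh}(2), the induced map $\pi(\mX_k)\to G/A$ lifts to $G$. Let $f_0$ be the composite of such a lift with $\spe$. Then
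\[
\sigma\mapsto\bigl(f(\sigma)f_0(\sigma)^{-1},\ f(\sigma)\bmod C_G(A)\bigr)
\]
is a homomorphism to $A\rtimes(G/C_G(A))$. The first case applies to this group. So $f=f_0=1$ on $\ker\spe$.
\end{proof}

\subsection{Stratification of the base}
We begin with the elementary statement for one group.

\begin{lemma}\label{L:one}
Let $(X,D)$ be a pair of relative dimension one over an integral noetherian $\bF_p$-scheme $S$, and let $H$ be a finite group. Then $s\mapsto|\Hom(\pi(X_{\bar s}),H)|$ is constant on a dense open subset of $S$.
\end{lemma}
\begin{proof}
Let $\eta$ be the generic point. As specialization is surjective, the value at any $s$ is at most the value at $\eta$. All homomorphisms $\pi(X_{\bar\eta})\to H$ factor through one finite quotient $H'$. The corresponding Galois tame cover spreads out, with geometrically connected tame fibers, over a scheme that is dominant and of finite type over $S$. So $H'$ is a quotient of $\pi(X_{\bar s})$ for $s$ in a dense open subset, and there the opposite inequality holds.
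\end{proof}

\begin{theorem}\label{T:strat}
Let $(X,D)$ be a pair over a noetherian $\bF_p$-scheme $S$, and let $e\geq 0$. Then $S$ is a finite disjoint union of locally closed subsets, on each of which the functions
\[
s\mapsto|\Hom(\pi(X_{\bar s}),G)|,\qquad G\in\mG_e,
\]
are all constant. A specialization homomorphism between two points of the same stratum induces a bijection on $\Hom(-,G)$ for every $G\in\mG_e$.
\end{theorem}
\begin{proof}
The last assertion follows from the first, because specialization is surjective. By noetherian induction, we may assume that $S$ is affine and integral, with generic point $\eta$, and it is enough to find a dense open subset on which the functions are constant. Let $d$ be the relative dimension. We may assume that $d\geq 1$.

Embed $X$ into a projective space over $S$ with degree $\geq 3$. Let $\Lambda$ be the $S$-scheme of tuples of hyperplanes $(H_1,\ldots,H_d)$ such that $C=X\cap H_1\cap\cdots\cap H_{d-1}$ is a smooth curve and $C\cap(D+H_d)$ is finite \'etale. It is open in a product of dual projective spaces, and fiberwise dense by Bertini's theorem. Over $\Lambda$ we obtain a hyperbolic pair $(C,C\cap(D+H_d))$, of some type $(g,r)$.

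By Lemma \ref{L:one}, there is a dense open subset $\Lambda'\subset\Lambda$ on which $|\Hom(\pi(C_{\bar\lambda}),H)|$ is constant for each group $H$ of order $\leq N(g,r,p,e)$. The image $S'$ of $\Lambda'$ in $S$ is open and dense. We show that it has the required property.

Let $s\in S'$. Choose $R$ and a morphism $\Spec R\to S$ that maps the closed point to $s$ and the generic point to $\eta$. We must show that every $f:\pi(X_\Kb)\to G$ with $G\in\mG_e$ factors through $\spe$. Let $L/\Kb(X)$ be the Galois extension defined by $\ker f$.

Let $R'$ be a complete discrete valuation ring, with fraction field $K'$ and algebraically closed residue field $k'$, that dominates the local ring of $\Lambda_R$ at the generic point of its closed fiber. The fiber $\Lambda_s$ is irreducible and meets $\Lambda'$, so $\Spec R'$ maps into $\Lambda'$. By the choice of $\Lambda'$ and the surjectivity of specialization, the curve $C_{R'}$ satisfies the hypothesis of Theorem \ref{T:sp}. We apply that theorem to the restriction of $f$ to $C$. It shows that $L\cdot\overline{K'}(C)$ is unramified over $\overline{K'}(C)$ at the valuation $\xi'$ of the closed fiber.

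The generic point of $C_{k'}$ maps to the generic point of $X_k$, so $\xi'$ extends the valuation $\xi$ of $\Kb(X)$. Thus a residue field $\kappa$ of $L$ above $\xi$ is contained in a finite separable extension $\kappa'$ of $k'(C)$. We claim that $\kappa/k(X)$ is separable.

If it is not, let $\kappa_0$ be the separable closure of $k(X)$ in $\kappa$. Choose $t\in\kappa_0$ that is a $p$th power in $\kappa$ but not in $\kappa_0$. Then $dt$ is a non-zero element of $\kappa_0\otimes\Omega_{k(X)/k}$, and its image in $\Omega_{\kappa'/k'}=\kappa'\otimes\Omega_{k'(C)/k'}$ vanishes. So the tangent line of $C$ at its generic point lies in a hyperplane of the tangent space of $X_k$, and this hyperplane is defined over an algebraic extension of $k(X)$. But $H_1,\ldots,H_{d-1}$ are generic among the hyperplanes through the generic point of $X_k$, so the tangent line is the generic line in that tangent space. This is a contradiction, and the claim follows.

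Finally, the value group of $\xi$ is divisible. By the stability theorem \cite[Theorem 1.1]{Ku}, a valued function field without transcendence defect over an algebraically closed field, such as $(\Kb(X),\xi)$, is defectless. So the order of the inertia group of $L$ at $\xi$ equals the inseparable degree of $\kappa/k(X)$, which is one. Hence $f$ factors through $\spe$.
\end{proof}

\begin{remark}
The stratification has to depend on $e$. For a non-isotrivial family of curves of genus $\geq 2$ over a variety over $\overline\bF_p$, specialization from the generic point to a closed point is never an isomorphism, by \cite{Ta}. So no closed point lies in the generic stratum for all $e$.
\end{remark}

\begin{cor}\label{C:locsys}
Let $(X,D)$ and $S$ be as in Theorem \ref{T:strat}, and fix $n$ and $e$. There is a finite stratification of $S$ with the following property. Let $E$ be a finite field $\bF_q$, or a non-archimedean local field with residue field $\bF_q$, such that $p\nmid q$ and $|\GL_n(\bF_q)|_p\leq p^e$. Then specialization within a stratum induces a bijection on continuous representations of $\pi(X_{\bar s})$ in $\GL_n(E)$.
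\end{cor}
\begin{proof}
If $E$ is local, a compact subgroup of $\GL_n(E)$ is conjugate into $\GL_n(\mO_E)$, and the kernel of reduction to $\GL_n(\bF_q)$ has order prime to $p$. So in both cases every finite quotient of the image of a representation lies in $\mG_{2e}$.
\end{proof}

\begin{remark}
For example, for fixed $n$ and $\ell\neq p$, one stratification works for all finite extensions of $\bQ_\ell$ of residue degree prime to $p$. We do not know whether one stratification works for all representations in $\GL_n(\overline\bF_\ell)$. The Sylow $p$-subgroups of their images have bounded rank but unbounded order, so Proposition \ref{P:bounded} does not apply.
\end{remark}

\subsection{Wild monodromy}
The next lemma is a standard fact about tame covers of stable curves (compare \cite{Sa}). We give a proof in the language of \S\ref{SS:patch}.

\begin{lemma}\label{L:descent}
Let $(X,D)$ be a hyperbolic pair over $K$ with a stable marked model $\mX$ over $R$. Let $W\to X_\Kb$ be a Galois tame cover that is unramified at the valuations given by the components of $\mX_k$. Then $W\to X_\Kb$ descends to a finite tame extension of $K$ over which $W$ has a stable marked model.
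\end{lemma}
\begin{proof}
Let $m$ be the prime-to-$p$ part of the degree of the cover. After replacing $K$ by $K(\varpi^{1/m})$, every node of $\mX$ has an equation $uv=a$ with $a$ an $m$th power. Let $\mP$ be the set of nodes and marked points. If there are none, let $\mP$ consist of one arbitrary point; the argument for marked points below applies to it, with $j=1$.

Choose a finite extension $K'/K$ over which the cover is defined, Galois, and unramified at the generic points of the closed fiber. We mark objects over $K'$ by a prime, and let $E'$ be the function field of the cover. By purity, $E'\otimes F'_U$ is the unramified lift of an \'etale cover of $U$. So it comes from an unramified $F_U$-algebra.

We claim that each factor $E_1$ of $E'\otimes F'_P$ is of the form $F'_P(u^{1/j})$ with $j\mid m$. At a marked point, with $u=0$ the marked section, this is Abhyankar's lemma. At a node, write $uv=\varpi'^b$. The ring $R'[[u_1,v_1]]/(u_1v_1-\varpi')$, with $u=u_1^b$ and $v=v_1^b$, is regular and finite over $\widehat R'_P$. By purity the cover splits over it, so $E_1\subset F'_P(u^{1/b})$. Along the branch where $u$ is a unit, the latter field has residue extension $k((u^{1/b}))/k((u))$, of degree $b$. So its largest subextension unramified there is $F'_P(u^{1/b_0})$, where $b_0$ is the prime-to-$p$ part of $b$. This field contains $E_1$, and the claim follows from Kummer theory.

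Thus $E_1$ comes from $F_P(u^{1/j})$. This field is unramified along all branches at $P$, since at a node $a$ is a $j$th power. Unramified algebras over $F_\wp$ and over $F'_\wp$ form equivalent categories, so the gluing isomorphisms also descend. By Theorem \ref{T:patch}, applied over $K$ and over $K'$, there is an $F$-algebra $E$ with $E\otimes_KK'\cong E'$.

The normalization of $\mX$ in $E$ is \'etale over each $U$. Above $\mP$, its completed local rings are $R[[u^{1/j}]]$ or $R[[u^{1/j},v^{1/j}]]/(u^{1/j}v^{1/j}-a^{1/j})$. So it is a semistable marked curve. It is stable, because its log canonical bundle is the pullback of that of $\mX$.
\end{proof}

\begin{theorem}\label{T:mon}
Let $(X,D)$ be a hyperbolic pair of type $(g,r)$ over $K$, and let $e\geq 0$. There is a finite separable extension $K_e/K$, of degree bounded in terms of $g,r,p,e$, with the following properties.
\begin{enumerate}
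\item Let $Y\to X_\Kb$ be a Galois tame cover whose group $G$ satisfies $|G|_p\leq p^e$, or more generally a cover given by a finite quotient $G$ of $\pi^{(e)}$. Then the cover and the action of $G$ descend to a finite tame extension of $K_e$ over which $Y$ has semistable reduction.
\item The wild inertia group of $K_e$ has trivial image in $\on{Out}(\pi^{(e)})$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Bertini's theorem applied to $3(K_X+D)$, the curve $X-D$ has a point over a separable extension of $K$ of bounded degree. Over this extension, the arithmetic tame fundamental group is a semidirect product of $\pi(X_\Kb)$ and the Galois group. The group $\Gal(X_e/X_\Kb)$ is a characteristic quotient of $\pi(X_\Kb)$ of bounded order. After a further separable extension of bounded degree, the Galois group acts trivially on it, and then $X_e\to X_\Kb$ descends.

The genus and the number of marked points of $X_e$ are bounded. So a last separable extension of bounded degree makes its marked points rational, together with the $\ell$-torsion of its Jacobian for some $\ell\in\{3,5\}$ different from $p$. Over the resulting field $K_e$, the curve $X_e$ has a stable marked model (\cite[IX 4.7]{SGA7}, \cite{DM,Kn}).

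Let $W$ be the compositum of $Y$ and $X_e$. By Corollary \ref{C:absorb} and Lemma \ref{L:descent}, the cover $W\to X_e$ descends to a finite tame extension of $K_e$ over which $W$ has a stable marked model. The scheme of automorphisms of this model preserving the set of marked points is finite and unramified over the valuation ring (\cite{DM,Kn}), and this ring is strictly henselian. So all of $\Gal(W/X_\Kb)$ acts on the model. Its quotient by $\Gal(W/Y)$ is semistable by \cite[Appendice]{Ra1}, and it gives the required model of $Y$ with its $G$-action. This proves (1).

Let $\sigma$ be in the wild inertia group of $K_e$, and choose an automorphism of $\pi^{(e)}$ that represents it. By (1), this automorphism preserves every open normal subgroup and is inner on the quotient. By compactness it is inner, which proves (2).
\end{proof}

\begin{cor}\label{C:three}
There is a constant $B(p,e)$ with the following property. For every Galois cover of $\bP^1_{\overline\bQ}$ branched only over $0,1,\infty$ whose group $G$ satisfies $|G|_p\leq p^e$, the $p$-part of the ramification index of every prime above $p$ in its field of moduli (as a $G$-cover) is at most $B(p,e)$.
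\end{cor}
\begin{proof}
Apply Theorem \ref{T:mon} to $(\bP^1,\{0,1,\infty\})$ over the completion $K$ of the maximal unramified extension of $\bQ_p$. The wild inertia group of $K_e$ fixes every embedding of the field of moduli into $\Kb$. So the orbits of the wild inertia group of $K$ on these embeddings have at most $[K_e:K]$ elements. The sizes of these orbits are the $p$-parts of the ramification indices.
\end{proof}

\end{document}
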